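\documentclass[a4paper,aps,prl,amsmath,amssymb,onecolumn]{revtex4-2}
\usepackage{bbm}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\mathbbm{1}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newenvironment{pf}[1][Proof]{\par\medskip\noindent{\bf #1:} }{\hfill$\square$\par\medskip}

\begin{document}
\title{Operational extremality of Gaussian quantum states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gaussian states are known to minimize several entanglement measures at fixed covariance matrix. We prove that the Gaussian state can itself be produced, copy for copy, from any state with the same covariance matrix. For any finite number of parties and modes, $n$ copies of a state with finite second moments can be converted into $n$ independent copies of its Gaussian counterpart, with vanishing error in trace norm, by local operations, shared randomness and $o(n)$ qubits of communication. At each fixed accuracy the protocol depends only on the covariance matrix, and it also works for correlated sources. Gaussian extremality follows for asymptotically continuous regularized entanglement measures without any superadditivity assumption, in particular for the regularized relative entropy of entanglement and Rains bound. It also follows for conversion rates to and from arbitrary multipartite mixed states when sublinear quantum communication is allowed.
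\end{abstract}

\maketitle

The state of a continuous variable system is often characterized only through its covariance matrix (CM). It is then important to know which of the states compatible with the data is the least useful one. For many purposes the answer is the Gaussian state.

Wolf, Giedke and Cirac gave a general explanation \cite{WGC}. They showed that $f(\rho)\geq f(\rho_G)$, where $\rho_G$ is the Gaussian state with the first and second moments of $\rho$, whenever $f$ is continuous, additive, strongly superadditive and invariant under local unitaries. This applies to distillation rates, whose lower semicontinuity is treated in \cite{lsc}, and it led to a proof of the optimality of Gaussian attacks in cryptography \cite{GPC}. Strong superadditivity is a severe requirement, however. It fails for the entanglement of formation \cite{Hastings}, and the relative entropy of entanglement is not even additive \cite{VW}. By a different method, Gao and Adesso recently proved Gaussian extremality for the bipartite entanglement of formation and entanglement cost, and determined the classical capacity of all Gaussian channels \cite{GA}.

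These results compare particular functions of $\rho$ and $\rho_G$. They leave open whether one state can be turned into the other without loss. The central limit theorem \cite{CH}, its quantitative forms \cite{rates} and the Gaussification protocols based on it \cite{Browne} give one nearly Gaussian output from many inputs. The interferometer of \cite{WGC} has $n$ nearly Gaussian outputs, but they are correlated. Leverrier's Gaussian de Finetti theorem \cite{Lev} approximates a vanishing fraction of the copies by a mixture of Gaussian tensor powers. Exponential de Finetti theorems \cite{Renner,RC} keep most copies, but only give tensor powers with defects. The effect of such defects on entanglement measures and rates has recently been studied in \cite{MSR,almost}.

Here we prove that $\rho^{\otimes n}$ can be converted into $\rho_G^{\otimes n}$, with the error measured on all copies jointly and with a negligible amount of communication. The Gaussian state is thus a least element, in the order of asymptotic convertibility, among all states with a given CM. We apply this to entanglement measures, to conversion rates and to secret key distillation from arbitrary sources.

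We first fix the notation. A system of $N$ modes, with quadratures $R=(Q_1,P_1,\ldots,Q_N,P_N)$, is shared among $M$ parties. A state $\rho$ has means $d_a=\tr[\rho R_a]$ and CM $\Gamma_{ab}=\tr[\rho\{R_a-d_a,R_b-d_b\}]$, so that the vacuum has CM $\id$. The centered Gaussian state $\gamma_\Gamma$ is defined by
\begin{equation}\label{char}
\tr[\gamma_\Gamma e^{i\xi\cdot R}]=e^{-\xi\cdot\Gamma\xi/4}.
\end{equation}
Gaussian unitaries are understood to contain no displacement. We write $\hat N$ for the total photon number and $[\phi]=|\phi\rangle\langle\phi|$. Logarithms are binary. A {\it protocol of cost $q$} consists of local channels, shared randomness, and messages of at most $q$ qubits in total. Classical messages count towards the cost.

To describe sources that are not tensor powers, imagine heterodyning all modes of a state $\omega$ of $n$ copies of the system. Scale the outcomes $x_1,\ldots,x_n\in\mathbb R^{2N}$ so that a centered state with CM $\Gamma$ gives $\mathbb E\,xx^T=\Gamma+\id$. The {\it empirical CM} is $\hat\Gamma=\frac1n\sum_ix_ix_i^T-\id$. We call $\omega$ {\it $(\Gamma,r)$-typical} if
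\begin{equation}
\Pr\big[\|\hat\Gamma-\Gamma\|>r\big]\leq r .
\end{equation}
This measurement only serves as a definition. By the weak law of large numbers, if $\rho$ is centered with CM $\Gamma$ and $r>0$, then $\rho^{\otimes n}$ is $(\Gamma,r)$-typical for all large $n$.

\begin{theorem}\label{thm}
Let $\Gamma$ be any CM of an $M$-partite system and let $\epsilon>0$. There is an $r>0$ such that, for all large $n$, a single protocol $\Lambda_n$ of cost at most $\epsilon n$ satisfies
\begin{equation}\label{main}
\big\|\Lambda_n(\omega)-\gamma_\Gamma^{\otimes n}\big\|_1\leq\epsilon
\end{equation}
for every $(\Gamma,r)$-typical state $\omega$ of $n$ copies. In particular, for every state $\rho$ with finite second moments there are protocols of cost $o(n)$ with
\begin{equation}\label{iid}
\big\|\Lambda_n(\rho^{\otimes n})-\rho_G^{\otimes n}\big\|_1\rightarrow0 .
\end{equation}
\end{theorem}

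No moments beyond the second are required, and $\rho_G$ need not have full rank or be distillable. The rate one cannot be improved in general, as a pure entangled Gaussian input shows.

The protocol has three stages. First, all parties mix their copies in the same random interferometer. This removes all structure except that carried by the collective quadratic observables $\sum_i\{R_{a,i},R_{b,i}\}$. Second, they measure these observables weakly. Third, they cancel the observed deviation from $\Gamma$ by feedback. The fluctuations of the input are then replaced by the noise of the measurement, which we tune to be exactly the fluctuations of $\gamma_\Gamma^{\otimes n}$. The last two stages are nonlocal, but they act so weakly on each copy that only $o(n)$ photons have to travel.

We make this precise in two lemmas. For $O\in{\rm O}(n)$, the rotation $R_{a,i}\mapsto\sum_jO_{ij}R_{a,j}$ is a local passive unitary. Given $\delta\in(0,1/3)$, let $\mathcal T$ be the map that applies a Haar random rotation and discards $k=\lceil\delta n\rceil$ copies, leaving $m=n-k$. Its cost is zero. The first lemma reduces the problem to Gaussian inputs.

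\begin{lemma}\label{lem1}
For every $\delta$ there is an $\epsilon'>0$ such that the following holds for each CM $\Gamma$, each $r\in(0,\delta]$ and all large $n$. If a channel $\Lambda$ and a state $\tau$ satisfy $\|\Lambda(\gamma_{\Gamma'}^{\otimes m})-\tau\|_1\leq\epsilon'$ for all CMs $\Gamma'$ with $\|\Gamma'-\Gamma\|\leq4r$, then $\|\Lambda(\mathcal T(\omega))-\tau\|_1\leq11\delta$ for every $(\Gamma,r)$-typical $\omega$.
\end{lemma}

We will need two classical sampling facts. For positive matrices write $X\approx Y$ if $(1-o(1))Y\leq X\leq(1+o(1))Y$.

{\it (S1) A random rotation does not change the distribution of $\hat\Gamma$. After it, the empirical CM $\hat\Gamma'$ of a prescribed constant fraction of the copies obeys $\hat\Gamma'+\id\approx\hat\Gamma+\id$ with probability $1-o(1)$, uniformly in $\omega$.} Indeed, a rotation multiplies the $2N\times n$ matrix $X$ of outcomes by $O^T$ from the right. Afterwards $X=(XX^T)^{1/2}Y$, where $Y$ consists of $2N$ rows of a Haar orthogonal matrix. For a coordinate projector $P$ of rank proportional to $n$, we have $(n/\tr P)\,YPY^T\to\id$ in probability.

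{\it (S2) In the state $\gamma_{\Gamma'}^{\otimes n}$ we have $\hat\Gamma+\id\approx\Gamma'+\id$ with probability $1-o(1)$, uniformly in $\Gamma'$.} This holds because the vectors $(\Gamma'+\id)^{-1/2}x_i$ are independent and standard normal.

\begin{pf}[Proof of Lem.~\ref{lem1}]
{\it Step 1: boundedly many defects.} We use the coherent state approach to de Finetti theorems \cite{CKMR,Renner}, which Leverrier developed for ${\rm U}(n)$-invariant Bosonic states \cite{Lev}.

Add $N$ purifying modes to each copy, so that it has $\nu=2N$ modes. The centered pure Gaussian states of one copy are
\begin{equation}
\psi_Z=\det(\id-Z\bar Z)^{1/4}\,e^{\frac12a^\dag\cdot Za^\dag}|0\rangle=U_Z|0\rangle ,
\end{equation}
where $Z$ is a complex symmetric $\nu\times\nu$ matrix with $\|Z\|<1$ and $U_Z$ is the corresponding squeezing unitary. Apart from the two normalization factors, $\langle\psi_W|\psi_Z\rangle$ equals $\det(\id-\bar WZ)^{-1/2}$.

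Let $\mathcal I_j$ be the space of ${\rm O}(j)$-invariant vectors of $j$ copies. By the first fundamental theorem of invariant theory \cite{Weyl}, it is generated from the vacuum by the pair creation operators $\sum_ia^\dag_{b,i}a^\dag_{c,i}$. It is therefore the closed span of the $\psi_Z^{\otimes j}$. The measure $d\mu=\det(\id-Z\bar Z)^{-\nu-1}dZ$ is invariant under the action of Gaussian unitaries on $Z$. We use the following classical result \cite{Hua}. For $j>2\nu$, the holomorphic functions that are square integrable for $\det(\id-Z\bar Z)^{j/2}d\mu$ have reproducing kernel $c_j\det(\id-\bar WZ)^{-j/2}$, where
\begin{equation}\label{cj}
c_j^{-1}=\int\det(\id-Z\bar Z)^{j/2}d\mu,\qquad c_j\propto\prod_{1\leq b\leq c\leq\nu}(j-b-c).
\end{equation}
Taking matrix elements between the vectors $\psi_W^{\otimes j}$, we see that $c_j\int[\psi_Z]^{\otimes j}d\mu$ is the projector onto $\mathcal I_j$.

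Rotations have real matrix elements in the Fock basis. The canonical purification of the randomly rotated state $\omega$ is thus a vector $\Psi\in\mathcal I_n\subset\mathcal I_m\otimes\mathcal I_k$. Inserting the projector onto $\mathcal I_k$ gives
\begin{equation}\label{mix}
\mathcal T(\omega)=\int p(dZ)\,\mathcal P_Z([\phi_Z]),\qquad
\mathcal P_Z(X)=\tr_{\rm pur}\big[U_Z^{\otimes m}XU_Z^{\dag\otimes m}\big].
\end{equation}
Here $\tr_{\rm pur}$ removes the purifying modes, $\phi_Z\in\mathcal I_m$ is the normalization of $\tilde\phi_Z=(U_Z^{\dag\otimes m}\otimes\langle\psi_Z^{\otimes k}|)\Psi$, and $p(dZ)=c_k\|\tilde\phi_Z\|^2d\mu$ is a probability measure.

To bound the photon number of $\phi_Z$, consider the bounded operator
\begin{equation}
X_L=c_k\int U_Z^{\otimes m}\min(\hat N,L)\,U_Z^{\dag\otimes m}\otimes[\psi_Z]^{\otimes k}\,d\mu .
\end{equation}
It commutes with $U^{\otimes n}$ for every Gaussian unitary $U$, because $\mu$ is invariant and $UU_Z$ equals some $U_{Z'}$ times a passive unitary. Taking $U=e^{it\hat N}$ shows that the vacuum is an eigenvector of $X_L$. All $\psi_Z^{\otimes n}$ are then eigenvectors with the same eigenvalue, so $\langle\Psi|X_L|\Psi\rangle=\langle0|X_L|0\rangle$. If $z_l$ are the singular values of $Z$, the mean photon number of $U_Z^\dag|0\rangle$ is $\sum_lz_l^2/(1-z_l^2)\leq\det(\id-Z\bar Z)^{-1}-1$. Letting $L\to\infty$ and using Eq.~(\ref{cj}), we obtain for large $n$
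\begin{equation}\label{defects}
\int p(dZ)\,\langle\phi_Z|\hat N|\phi_Z\rangle\leq m\Big(\frac{c_k}{c_{k-2}}-1\Big)\leq\frac{C_N}{\delta},
\end{equation}
where $C_N$ depends only on $N$.

Put $\ell=\lceil C_N/\delta^3\rceil$. Let $\phi'_Z\in\mathcal I_m$ be the normalized projection of $\phi_Z$ onto $\hat N\leq\ell$, or the vacuum if this projection vanishes. Since $\|[\phi_Z]-[\phi_Z']\|_1\leq2(\langle\phi_Z|\hat N|\phi_Z\rangle/\ell)^{1/2}$, the state $\omega'=\int p(dZ)\mathcal P_Z([\phi'_Z])$ satisfies
\begin{equation}\label{trunc}
\|\omega'-\mathcal T(\omega)\|_1\leq2\delta .
\end{equation}

{\it Step 2: from Gaussian states to states with defects.} We claim that there is an $\epsilon'>0$, depending only on $N$ and $\delta$, with the following property for large $m$. If a linear map $\mathcal L$ from the trace class to a normed space has norm at most $2$, and
\begin{equation}\label{hyp}
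\big\|\mathcal L\big([\psi_{W/\sqrt m}]^{\otimes m}\big)\big\|\leq\epsilon'\quad\text{for all }\|W\|\leq1,
\end{equation}
then $\|\mathcal L([\phi])\|\leq\delta$ for every unit vector $\phi\in\mathcal I_m$ with at most $\ell$ photons.

Otherwise there are counterexamples $\mathcal L_m,\phi_m$ along a sequence with $m\to\infty$ and $\epsilon'\to0$. By the Hahn--Banach theorem we may take $\mathcal L_m$ to be scalar valued. The vectors $e_m(W)=\exp\big(\sum_ia_i^\dag\cdot Wa_i^\dag/(2\sqrt m)\big)|0\rangle$ are proportional to $\psi_{W/\sqrt m}^{\otimes m}$, and
\begin{equation}\label{gram}
\langle e_m(W')|e_m(W)\rangle=\det(\id-\bar W'W/m)^{-m/2}\rightarrow e^{\tr[\bar W'W]/2}
\end{equation}
locally uniformly. Choose coordinates $w$ of $W$ that are orthonormal for $\tr[\bar W'W]/2$, and expand $e_m(W)=\sum_\alpha w^\alpha v_{m,\alpha}/\sqrt{\alpha!}$. By Eq.~(\ref{gram}), $\langle v_{m,\alpha}|v_{m,\beta}\rangle\to\delta_{\alpha\beta}$. The $v_{m,\alpha}$ with $2|\alpha|\leq\ell$ span the invariant vectors with at most $\ell$ photons, so $\phi_m$ is a combination of them with bounded coefficients.

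The functions $\mathcal L_m(|e_m(W)\rangle\langle e_m(W')|)$ are holomorphic in $(W,\bar W')$ and uniformly bounded for $\|W\|,\|W'\|<1$. Any locally uniform limit of a subsequence vanishes for $W'=W$ by Eq.~(\ref{hyp}), and hence vanishes identically. By Montel's theorem the functions tend to zero locally uniformly, and so do their Taylor coefficients. Thus $\mathcal L_m(|v_{m,\alpha}\rangle\langle v_{m,\beta}|)\to0$ and $\mathcal L_m([\phi_m])\to0$, a contradiction.

{\it Step 3: locating the mixture.} Let $\Gamma_Z$ be the CM of $\tr_{\rm pur}[\psi_Z]$. For $\|W\|\leq1$ the CM of $\psi_{W/\sqrt m}$ is $\id+O(m^{-1/2})$. Hence
\begin{equation}\label{near}
\mathcal P_Z\big([\psi_{W/\sqrt m}]^{\otimes m}\big)=\gamma_{\Gamma'}^{\otimes m}\quad\text{with}\quad\Gamma'\approx\Gamma_Z,
\end{equation}
uniformly in $Z$ and $W$. Call $Z$ good if $\|\Gamma_Z-\Gamma\|\leq3r$. For good $Z$ and large $n$ we have $\|\Gamma'-\Gamma\|\leq4r$. Step 2, applied to $\mathcal L(X)=\Lambda(\mathcal P_Z(X))-\tau\tr X$, then gives $\|\Lambda(\mathcal P_Z([\phi'_Z]))-\tau\|_1\leq\delta$.

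Now consider the test that accepts if the empirical CM of the $m$ copies is within $2r$ of $\Gamma$. If $Z$ is not good, then by (S2) it accepts the states (\ref{near}) with probability $o(1)$, uniformly. By Step 2 it accepts $\mathcal P_Z([\phi'_Z])$ with probability at most $\delta$. On the other hand, by (S1) it accepts $\mathcal T(\omega)$ with probability at least $1-r-o(1)\geq1-2\delta$. By Eq.~(\ref{trunc}) it accepts $\omega'$ with probability at least $1-3\delta$. The $Z$ that are not good therefore have total weight at most $4\delta$. The error is at most $2\delta+\delta+2\cdot4\delta=11\delta$.
\end{pf}

It remains to treat Gaussian inputs whose CM is close to $\Gamma$ but unknown.

\begin{lemma}\label{lem2}
Fix a CM $\Gamma$. For small $r>0$ and $n\geq r^{-4}$ there are protocols $\Lambda_{n,r}$ of cost at most $\epsilon(r)n$ such that $\|\Lambda_{n,r}(\gamma_{\Gamma'}^{\otimes n})-\gamma_\Gamma^{\otimes n}\|_1\leq\epsilon(r)$ for all CMs $\Gamma'$ with $\|\Gamma'-\Gamma\|\leq r$, where $\epsilon(r)\to0$ as $r\to0$.
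\end{lemma}

\begin{pf}
All limits refer to an arbitrary sequence of admissible triples $(r,n,\Gamma')$ with $r\to0$. Constants may depend on $\Gamma$. We have to show that the cost is $o(n)$ and the error is $o(1)$.

{\it Step 1: weak gates are cheap} (cf.\ \cite{CDKL}). The space of $n$ modes with at most $\kappa n$ photons has dimension at most $2^{ng(\kappa)}$, where $g(\kappa)=(\kappa+1)\log(\kappa+1)-\kappa\log\kappa$. If $n$ modes exceed this cutoff with probability $p$, they can thus be transmitted with $ng(\kappa)+1$ qubits, while the purified global state changes by at most $2\sqrt p$ in norm. In a circuit these errors add, and each of them may be evaluated on the state of the ideal circuit.

Let $X,Y$ be quadratures of different parties. Let $Q_0,P_0$ belong to an auxiliary bus mode, initially in the vacuum. The bus identity \cite{bus}
\begin{equation}\label{bus}
e^{i\lambda XP_0}e^{i\lambda'YQ_0}e^{-i\lambda XP_0}e^{-i\lambda'YQ_0}=e^{i\lambda\lambda'XY},
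\end{equation}
with $|\lambda|=|\lambda'|=\sqrt{|\theta|}$, implements $e^{i\theta XY}$ by local gates and three transmissions of the bus. In transit, the bus has mean photon number at most $|\theta|\langle X^2+Y^2\rangle/2$. By the inverse function theorem, a Gaussian unitary $U$ with symplectic matrix $\id+O(\theta)$ is, up to a phase, a product in a fixed order of gates $e^{i\theta_{ab}\{R_a,R_b\}}$ with $\theta_{ab}=O(\theta)$. Each factor is local or of the form (\ref{bus}).

On inputs with mean photon number $O(n)$, the unitary $U^{\otimes n}$ therefore needs $O(1)$ transmissions of $n$ modes with mean photon number $O(\theta n)$. With $\kappa=\sqrt\theta$ and Markov's inequality, its cost is $o(n)$ and its error is $o(1)$ whenever $\theta\to0$.

{\it Step 2: resetting the pure normal modes.} By Williamson's theorem, $\gamma_\Gamma$ is a product of thermal states of normal modes, which are in general nonlocal. Let $c$ annihilate a normal mode of temperature zero. In $\gamma_{\Gamma'}$ we have $\langle c^\dag c\rangle=O(r)$. We swap this mode with a vacuum mode $b$ of party 1 and discard $b$.

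Write $c=\sum_\alpha c_\alpha$, with $c_\alpha$ linear in the quadratures of party $\alpha$, and put $B_\alpha=i(c_\alpha b^\dag-c_\alpha^\dag b)$. The swap consists of $L=\lceil r^{-1/2}\rceil$ slices
\begin{equation}
e^{-i\theta\sum_\alpha B_\alpha}=U\prod_\alpha e^{-i\theta B_\alpha},\qquad\theta=\frac{\pi}{2L},
\end{equation}
where $U$ has symplectic matrix $\id+O(\theta^2)=\id+O(r)$. The product is implemented by passing $b$ around the parties, and $U$ by the circuit of Step 1. After $l$ slices, $\langle b^\dag b\rangle$ is $\sin^2(l\theta)$ times the initial value of $\langle c^\dag c\rangle$, hence $O(r)$. Within a slice, $b$ changes in the Heisenberg picture by a combination of quadratures with coefficients $O(\sqrt r)$. So every transmitted mode has mean photon number $O(r)$.

The ideal state is always a tensor power of a Gaussian state with bounded CM. For a cutoff $\kappa$ equal to a large multiple of $r$, Chebyshev's inequality gives $p=O(1/(nr^2))=O(r^2)$. The $O(L)$ transmissions thus have total error $O(\sqrt r)$ and total cost $O(n\sqrt r\log(1/r))$.

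After this is done for all pure normal modes, they are in the vacuum and the state of the other normal modes is unchanged. If none remain, we are done. Otherwise $R$, $\Gamma$ and $\Gamma'$ will refer to the remaining normal modes. Then $\gamma_\Gamma$ has full rank and $\Gamma'-\Gamma=O(r)$.

{\it Step 3: measurement and feedback.} Let $\mathcal V$ be the space of real symmetric matrices of the size of $\Gamma$, with inner product $s\cdot t=\tr[st]$ and dimension $D$. For $s\in\mathcal V$ put $H(s)=\sum_{ab}s_{ab}\{R_a,R_b\}$ and $G(s)=e^{iH(s)}$. Define a real symmetric operator $\Sigma$ and a real antisymmetric operator $A$ on $\mathcal V$ by
\begin{equation}\label{SA}
\tr\big[\gamma_\Gamma\,(H(s)-s\cdot\Gamma)(H(t)-t\cdot\Gamma)\big]=s\cdot(\Sigma+\tfrac i2A)\,t .
\end{equation}
Since $\gamma_\Gamma$ has full rank, $\Sigma+iA/2>0$. Hence $\Sigma>0$, and $\tilde A=\frac12\Sigma^{-1/2}A\Sigma^{-1/2}$ has norm less than one. Define $C>0$ by
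\begin{equation}
C^{-1}=2\,\Sigma^{1/2}\Big(\id+\sqrt{\id-\tilde A^T\tilde A}\Big)\Sigma^{1/2}.
\end{equation}
As $\tilde A$ commutes with $\tilde A^T\tilde A$, the operator $ACA^T$ is given by the same expression with a minus sign before the root. Therefore
\begin{equation}\label{tune}
C^{-1}+ACA^T=4\Sigma .
\end{equation}

Let $f$ be the square root of the centered normal density on $\mathcal V$ with covariance $C$. Party 1 prepares a pointer with wave function $f(s)$. The unitary $G(s/\sqrt n)^{\otimes n}$ is applied, controlled by $s$, and party 1 measures the variable $y$ conjugate to $s$. The Kraus operators are
\begin{equation}
K_y=(2\pi)^{-D/2}\int ds\,f(s)\,e^{-is\cdot y}\,G(s/\sqrt n)^{\otimes n}.
\end{equation}
For the feedback put $\eta=\sqrt r$ and
\begin{equation}
\Gamma_y=\Gamma-\frac{1-\eta}{\eta}\Big(\frac{y}{\sqrt n}-\Gamma\Big).
\end{equation}
Fix a small ball of valid CMs around $\Gamma$, and replace $\Gamma_y$ by $\Gamma$ if it lies outside this ball. Party 1 prepares auxiliary modes in the state $\gamma_{\Gamma_y}^{\otimes n}$. They are mixed with the normal modes on beam splitters of reflectivity $\eta$ and then discarded. When no replacement occurs, this acts on CMs as
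\begin{equation}\label{fb}
\Gamma''\mapsto(1-\eta)\Gamma''+\eta\Gamma_y=\Gamma+(1-\eta)\big(\Gamma''-y/\sqrt n\big).
\end{equation}

Both operations are cheap. In the controlled unitary, replace $s$ by its rounding $\tilde s$ to a grid of spacing $1/n$ if $|s|\leq n^{1/4}$, and by $\tilde s=0$ otherwise. By Duhamel's formula, rounding changes each purified copy by $O(n^{-3/2})$. The tail of $f$ has vanishing weight, so the total change is $o(1)$. The value $\tilde s$ can be copied coherently to all parties, and later uncopied, with $O(\log n)$ qubits. In between they apply Step 1, with $\theta=O(n^{-1/4})$ and a cutoff independent of $\tilde s$. The error bound is uniform in $\tilde s$ and thus holds for superpositions. Party 1 corrects the known $\tilde s$-dependent phase. The feedback is covered by Step 1 with $\theta=O(\sqrt\eta)$, since its input has mean photon number $O(n)$ on average over $y$. It now suffices to compute the output of the ideal operations.

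{\it Step 4: complex covariance matrices.} The following expansion is in the spirit of quantum local asymptotic normality \cite{LAN}, although we need no result from that theory. For complex symmetric $\Gamma''$ near $\Gamma$, Eq.~(\ref{char}) defines an operator $\gamma_{\Gamma''}$ of trace one. It depends holomorphically on $\Gamma''$ in trace norm, since Weyl quantization maps Schwartz functions continuously into the trace class \cite{KKW}.

Let $s,s'\in\mathcal V$ be small, $t=s-s'$ and $u=(s+s')/2$. The operator $G(s)\gamma_{\Gamma'}G(s')^\dag$ is a partial trace of $|\psi\rangle\langle\psi'|$ for two centered Gaussian vectors, so its characteristic function is Gaussian. Thus it equals $e^{z}\gamma_{\Gamma''}$, with $z$ and $\Gamma''$ smooth in $(\Gamma',s,s')$. We expand $e^z=\tr[\gamma_{\Gamma'}G(s')^\dag G(s)]$ to second order and $e^z\,h\cdot\Gamma''=\tr[\gamma_{\Gamma'}G(s')^\dag H(h)G(s)]$, $h\in\mathcal V$, to first order. This gives
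\begin{align}
z&=i\,t\cdot\Gamma'-\tfrac12\,t\cdot\Sigma't-\tfrac i2\,t\cdot A'u+O(|s|^3+|s'|^3),\label{exp1}\\
\Gamma''&=\Gamma'+i\Sigma't-A'u+O(|s|^2+|s'|^2),\label{exp2}
\end{align}
where $\Sigma',A'$ are defined by Eq.~(\ref{SA}) at $\Gamma'$ and tend to $\Sigma,A$ as $\Gamma'\to\Gamma$.

For complex symmetric $V$ put $F_n(V)=\gamma_{\Gamma+V/\sqrt n}^{\otimes n}$. On any bounded set of $V$ this is defined for large $n$. At $u=0$, the map $(\Gamma',t)\mapsto\Gamma''$ has invertible derivative at $(\Gamma,0)$. Every complex $\Gamma''$ near $\Gamma$ therefore arises from some real CM and some $t$, and unitary invariance of the trace norm gives $\|\gamma_{\Gamma''}\|_1=|e^{-z}|$. For $\Gamma''=\Gamma+V/\sqrt n$ we have $t=\Sigma^{-1}{\rm Im}V/\sqrt n+O(1/n)$. Consequently
\begin{equation}\label{norm}
\|F_n(V)\|_1\rightarrow\exp\big(\tfrac12\,{\rm Im}V\cdot\Sigma^{-1}{\rm Im}V\big)
\end{equation}
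locally uniformly.

Let $\mathcal B$ be the Banach space of bounded sequences of trace class operators modulo null sequences, with norm $\limsup\|\cdot\|_1$. By Eq.~(\ref{norm}) and Cauchy's estimates, the derivatives of the $F_n$ of each order are locally bounded, uniformly in $n$. The $F_n$ are thus locally equicontinuous and define an entire $\mathcal B$-valued function $F$. Its norm is the right side of Eq.~(\ref{norm}). Our goal is to show that the outputs represent $F(0)$.

{\it Step 5: the output.} Write $y=\sqrt n\,\Gamma'+x$, and let $\varrho_n(x)\geq0$ be the unnormalized output for this outcome. For bounded $x$ we have $\Gamma_y-\Gamma=O(\sqrt r)$, so Eq.~(\ref{fb}) applies. It also holds for complex $\Gamma''$, as one sees from the characteristic function. We insert Eqs.~(\ref{exp1}) and (\ref{exp2}), at $s/\sqrt n$ and $s'/\sqrt n$, into $K_y\gamma_{\Gamma'}^{\otimes n}K_y^\dag$. Using $f(s)f(s')=f(u)^2e^{-t\cdot C^{-1}t/8}$, we find that $\varrho_n(x)$ represents
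\begin{equation}\label{out}
\varrho(x)=(2\pi)^{-D}\int du\,dt\,f(u)^2\,e^{-it\cdot v-\frac12t\cdot Jt}\,F(i\Sigma t-Au-x),
\end{equation}
where $v=x+Au/2$ and $J=\Sigma+C^{-1}/4$. To justify the limit, note that the exact integrand has trace norm at most $f(s)f(s')$, so that large $s,s'$ are uniformly negligible. On compact sets the expansions are uniform, and equicontinuity allows us to exchange integration with the passage to $\mathcal B$. The same applies to integrals over bounded sets of $x$.

Shift the contour by substituting $t=w-iJ^{-1}v$ with real $w$. This is permitted because $F$ is entire and, by Eq.~(\ref{norm}), the integrand decays like $e^{-w\cdot C^{-1}w/8}$ throughout the shift. Integrating over $x$, or equivalently over $v$, we obtain
\begin{equation}\label{expect}
\int dx\,\varrho(x)=\mathbb E\,F(Y),\qquad Y=i\Sigma w-(\id-\Sigma J^{-1})v-\tfrac12Au ,
\end{equation}
where $w,v,u$ are independent centered normal vectors with covariances $J^{-1},J,C$. The expectation converges absolutely, since $\|F(Y)\|=e^{w\cdot\Sigma w/2}$ and $J>\Sigma$. Regarding $Y$ as a vector in $\mathbb C^D$, we find from Eq.~(\ref{tune})
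\begin{align}
\mathbb E\,YY^T&=-\Sigma J^{-1}\Sigma+(\id-\Sigma J^{-1})J(\id-J^{-1}\Sigma)+\tfrac14ACA^T\nonumber\\
&=\tfrac14\big(C^{-1}+ACA^T\big)-\Sigma=0 .
\end{align}
A centered complex Gaussian vector with this property has the same distribution as $e^{i\vartheta}Y$ for every real $\vartheta$. Averaging over $\vartheta$ and using the mean value property of $F$ gives $\mathbb E\,F(Y)=F(0)$.

It follows that $\limsup\|\int_{|x|\leq x_0}\varrho_n(x)dx-\gamma_\Gamma^{\otimes n}\|_1$ tends to zero as $x_0\to\infty$. The rest of the output is positive and the total trace is one, so the trace norm of the rest vanishes in the same limit. Hence $\|\int\varrho_n(x)dx-\gamma_\Gamma^{\otimes n}\|_1\to0$.
\end{pf}

\begin{pf}[Proof of Thm.~\ref{thm}]
By the photon number cutoff used above, party 1 can prepare and distribute $k$ copies of $\gamma_\Gamma$ at cost $O(k)$ and with vanishing error. Choose $\delta\leq\epsilon/12$ so small that this cost is at most $\epsilon n/2$. Take $\epsilon'$ from Lem.~\ref{lem1}, and choose $r\leq\delta$ with $\epsilon(4r)\leq\min(\epsilon',\epsilon/2)$. The protocol applies $\mathcal T$, then $\Lambda_{m,4r}$, and finally appends $k$ fresh copies. By the two lemmas its cost is at most $\epsilon n$ and its error is at most $11\delta+o(1)\leq\epsilon$. For Eq.~(\ref{iid}), remove the means by local displacements, let $\epsilon$ decrease sufficiently slowly with $n$, and restore the means.
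\end{pf}

Unlike the interferometer of the central limit theorem, our protocol uses the value of $\Gamma$. Some such knowledge is necessary at every positive rate, even for global operations.

\begin{proposition}\label{blind}
For no $a>0$ is there a sequence of channels with $\|\Lambda_n(\rho^{\otimes n})-\rho_G^{\otimes\lfloor an\rfloor}\|_1\to0$ for all single mode states $\rho$ of finite energy.
\end{proposition}

\begin{pf}
Suppose there is one. For an integer $j\geq6$ and $x\in[1,3]$, let $\rho_x=(1-x/j)|0\rangle\langle0|+(x/j)|j\rangle\langle j|$. Its Gaussian counterpart is thermal with mean photon number $x$. By dominated convergence, the error integrated over $x$ tends to zero. Hence there are $x_n\in[1,2]$ such that the errors at $x_n$ and at $x_n+n^{-1/2}$ both tend to zero. Pass to a subsequence with $x_n\to x$. The root fidelity of the two inputs tends to $\exp[-1/(8x(j-x))]$, and that of the two outputs to $\exp[-a/(8x(x+1))]$. Channels cannot decrease the fidelity, so $a\leq(x+1)/(j-x)\leq3/(j-2)$. This fails for large $j$.
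\end{pf}

\section{Entanglement measures}

Theorem~\ref{thm} allows us to replace the strong superadditivity assumed in \cite{WGC} by monotonicity. Let $E$ be a function on $M$-partite states, with values in $[0,\infty]$, that has the following two properties.

(a) A protocol of cost $q$ increases $E$ by at most a fixed multiple of $q$.

(b) If $\gamma$ is a centered Gaussian state, $\|\omega_n-\gamma^{\otimes n}\|_1\to0$, and $\omega_n$ is supported on $\hat N\leq O(n)$, then $E(\gamma^{\otimes n})\leq E(\omega_n)+o(n)$.

By teleportation, (a) holds if $E$ is monotone under local operations and classical communication (LOCC) and grows by a bounded amount when a Bell pair is added. Property (b) is a one-sided, energy constrained form of asymptotic continuity.

\begin{proposition}\label{propent}
If $E$ satisfies (a) and (b), then every $M$-partite state $\rho$ with finite second moments obeys $E(\rho_G^{\otimes n})\leq E(\rho^{\otimes n})+o(n)$. In particular, the regularization $E^\infty(\rho)=\limsup_nE(\rho^{\otimes n})/n$ satisfies $E^\infty(\rho_G)\leq E^\infty(\rho)$.
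\end{proposition}

\begin{pf}
By (a) we may assume that $\rho$ is centered. After the protocol of Eq.~(\ref{iid}), each party tests whether it holds more than $C_0n$ photons and, if so, replaces its modes by the vacuum. For a large constant $C_0$ this changes the state by $o(1)$. The resulting states $\omega_n$ satisfy $E(\omega_n)\leq E(\rho^{\otimes n})+o(n)$ by (a), and (b) applies to them.
\end{pf}

We examine three examples.

{\it (i) Relative entropy of entanglement.} Let $E_R(\omega)=\inf_{\tau\in\mathcal F}S(\omega\|\tau)$, where $\mathcal F$ is the set of fully separable states \cite{VP}, or the set of states with positive partial transpose across a given cut. This is an LOCC monotone that grows by at most one per added Bell pair, so (a) holds.

To verify (b), note that the product thermal state $\tau_0=2^{-\hat N-Nn}$ belongs to $\mathcal F$. For $\tau\in\mathcal F$ put $X=-\log[(\tau+\tau_0)/2]$ and $X_0=\hat N+Nn+1$. Operator monotonicity of the logarithm gives
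\begin{equation}
0\leq X\leq X_0,\qquad\tr[\omega_nX]-S(\omega_n)\leq S(\omega_n\|\tau)+1 .
\end{equation}
Choose purifications $\Phi,\Phi'$ of $\gamma^{\otimes n},\omega_n$ with $\|\Phi-\Phi'\|\to0$. Both $\|X_0\Phi\|$ and $\|X_0\Phi'\|$ are $O(n)$, so
\begin{equation}
\|X^{1/2}(\Phi-\Phi')\|^2\leq\|\Phi-\Phi'\|\,\|X_0(\Phi-\Phi')\|=o(n).
\end{equation}
As $\|X^{1/2}\Phi\|$ and $\|X^{1/2}\Phi'\|$ are $O(\sqrt n)$, we get $\tr[(\gamma^{\otimes n}-\omega_n)X]=o(n)$, uniformly in $\tau$. The average single copy marginal $\bar\omega_n$ tends to $\gamma$ and has bounded energy. The entropy is continuous on such sets \cite{Winter}, so $S(\omega_n)\leq nS(\bar\omega_n)\leq nS(\gamma)+o(n)$. Since $\mathcal F$ is convex,
\begin{equation}
E_R(\gamma^{\otimes n})\leq\tr[\gamma^{\otimes n}X]-nS(\gamma)\leq S(\omega_n\|\tau)+o(n).
\end{equation}
Taking the infimum over $\tau$ proves (b). Together with subadditivity, we conclude for any number of parties and modes that
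\begin{equation}\label{ER}
E_R^\infty(\rho_G)\leq E_R^\infty(\rho)\leq E_R(\rho).
\end{equation}

{\it (ii) Rains bound.} This bipartite quantity has the same form, with $\mathcal F$ the set of positive operators whose partial transpose has trace norm at most one \cite{Rains}. It satisfies (a) for the same reasons. The set is convex, contains $\tau_0$, and consists of operators of trace at most one. The proof of (b) is unchanged, and Eq.~(\ref{ER}) holds for the Rains bound too.

{\it (iii) Logarithmic negativity.} This measure is additive and satisfies (a), but Ref.~\cite{WGC} gives a state for which it violates Gaussian extremality. Hence (b) cannot be omitted.

\section{Conversion rates}

Let $\mathcal R(\rho\to\tau)$ be the supremum of the numbers of copies of $\tau$ obtainable per copy of $\rho$, with vanishing trace norm error, by LOCC and sublinear quantum communication \cite{LOCCq}. Composing an arbitrary conversion with Eq.~(\ref{iid}), on either side, gives the following.

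\begin{proposition}\label{proprate}
For every $M$-partite state $\rho$ with finite second moments and every $M$-partite state $\tau$,
\begin{equation}\label{rate}
\mathcal R(\rho\to\tau)\geq\mathcal R(\rho_G\to\tau),\qquad\mathcal R(\tau\to\rho)\leq\mathcal R(\tau\to\rho_G).
\end{equation}
\end{proposition}

If $\tau$ is a Bell pair, the communication in the second inequality can be paid for with a sublinear number of further pairs. We then recover the extremality of the entanglement cost, due to Gao and Adesso \cite{GA}. Their single-letter formula for the cost does not follow from our argument. The same reasoning applies to the cost of a multipartite state in GHZ states, since a GHZ state yields a Bell pair between any two parties.

In the main bipartite cases no quantum communication is needed.

\begin{proposition}\label{proplocc}
Let $\gamma_\Gamma$ be a bipartite state that is separable or has a non-positive partial transpose, and let $\epsilon\in(0,1)$. There is an $r>0$ such that, for all large $n$, one LOCC map takes every $(\Gamma,r)$-typical state to within $\epsilon$ of $\gamma_\Gamma^{\otimes\lfloor(1-\epsilon)n\rfloor}$. For states $\rho$ with such a CM, Eq.~(\ref{rate}) therefore holds for plain LOCC rates.
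\end{proposition}

\begin{pf}
A separable state can be prepared directly. A Gaussian state with non-positive partial transpose is distillable \cite{GDZC}. Some LOCC map thus turns a fixed number of copies of $\gamma_\Gamma$ into two qubits with Bell fidelity at least $0.95$. By continuity, the same map achieves fidelity at least $0.9$ on $\gamma_{\Gamma'}$ for all $\Gamma'$ near $\Gamma$. Twirl these pairs and apply the hashing protocol \cite{BDSW}, designed to identify any error pattern on at most $11\%$ of them. This yields Bell pairs at a fixed positive rate, with an error that vanishes uniformly in $\Gamma'$.

Spend a fraction $\epsilon/3$ of the copies in this way, and use the Bell pairs to teleport the messages of Lem.~\ref{lem2} for the other copies. For small $r$ there are enough pairs, and the error on Gaussian inputs is as small as we wish. Lemma~\ref{lem1} with $\delta=\epsilon/11$ completes the proof.
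\end{pf}

If one party holds a single mode, then a Gaussian state with positive partial transpose is separable \cite{WW}. In that case Prop.~\ref{proplocc} covers every CM.

\section{Secret key distillation}

Let $K^{\rm coll}(\rho)$ be the key rate that two parties can distill from independent copies of $\rho$, with unrestricted public discussion, when the eavesdropper holds the purification. Reference~\cite{WGC} compares this rate for $\rho$ and $\rho_G$. Since our protocol accepts correlated inputs, the independence of the copies can be dropped. Reductions from general to collective attacks are known for protocols with suitable symmetries and sufficiently small error \cite{RC,LevQKD}. The one below applies to any distillation protocol for the Gaussian state. We call a protocol $\epsilon$-secure on an input if the probability of not aborting, times the trace distance of the resulting state from an ideal key, is at most $\epsilon$.

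\begin{proposition}\label{propkey}
Let $\gamma_\Gamma$ be bipartite with non-positive partial transpose, $0<K_0<K^{\rm coll}(\gamma_\Gamma)$ and $\epsilon>0$. For all large $n$ there is a protocol of local operations and public communication that aborts or outputs $\lfloor K_0n\rfloor$ key bits, and that is $\epsilon$-secure on every state of $n$ copies. For each centered $\rho$ with CM $\Gamma$, its abort probability on $\rho^{\otimes n}$ tends to zero.
\end{proposition}

\begin{pf}
Take $r$ from Prop.~\ref{proplocc} for a small accuracy $\epsilon_1$. The parties apply a public random rotation and heterodyne $\lceil\epsilon_1n\rceil$ copies. They abort unless the empirical CM is within $r/2$ of $\Gamma$. The claim about $\rho^{\otimes n}$ follows from (S1).

Also by (S1), the probability that the test is passed while the empirical CM of the other copies would be farther than $r$ from $\Gamma$ is $o(1)$, uniformly in the input. For large $n$, either the test is passed with probability at most $\epsilon$, and there is nothing to prove, or the conditional state of the other copies is $(\Gamma,r)$-typical. The parties apply Prop.~\ref{proplocc} to these copies, followed by a key distillation protocol for $\gamma_\Gamma$.

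Before this last step, their state is within $\epsilon_1$ of a tensor power of $\gamma_\Gamma$. By Uhlmann's theorem, the joint state with the eavesdropper, including all public messages, is within $O(\sqrt{\epsilon_1})$ of an extension of that tensor power. Any extension arises from the purification by a channel on her side, so the key has error $O(\sqrt{\epsilon_1})+o(1)$. For small $\epsilon_1$ both the error and the key length are as claimed.
\end{pf}

The threshold $K^{\rm coll}(\gamma_\Gamma)$ is optimal, because $\gamma_\Gamma^{\otimes n}$ is one of the accepted sources.

Two questions remain open. Our proof uses compactness and gives no explicit rate at which the error and the communication per copy vanish. We also do not know whether quantum communication can be avoided when $\rho_G$ is bound entangled, or for general states of three or more parties.

\end{document}
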